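# On local approximation of the range of a random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a symmetric random walk with bounded steps on $\mathbb Z^d$, the number $R_n$ of distinct sites visited by time $n$ is called the range. The standardized range has a normal limit when $d\ge3$ (Jain and Pruitt (1971)) and a non-normal limit when $d=2$ (Le Gall (1986)). This paper deals with the individual probabilities $\mathbb P(R_n=k)$. We prove a local limit theorem, both uniformly and in total variation, in every dimension $d\ge2$. It follows that the renormalized self-intersection local time of planar Brownian motion has a $C^\infty$ density. For $d\ge4$, we show that a binomial or negative binomial distribution approximates the law of $R_n$ with total variation error $O(n^{-1/2})$, and we obtain the optimal Berry–Esseen rate.

## 1. Introduction and the main results

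Let $\{S_i,\ i\ge0\}$ be a random walk on $\mathbb Z^d$, $d\ge2$, with $S_0=0$. We assume that the step distribution is symmetric and has a finite support which generates $\mathbb Z^d$, as is the case for the simple random walk. The range is $R_n:=\#\{S_0,\ldots,S_n\}$. We write $\mu_n=\mathbb ER_n$, $\sigma_n^2=\operatorname{Var}R_n$ and

$$s_n=\begin{cases}n/\log^2(n+10),&d=2,\\ \sqrt{n\log(n+10)},&d=3,\\ \sqrt n,&d\ge4.\end{cases}$$

Note that $s_n$ is increasing and $s_n/n$ is decreasing.

The study of $R_n$ goes back to Dvoretzky and Erdős (1951). By Jain and Orey (1968), Jain and Pruitt (1971, 1972) and Le Gall (1986),

$$\lim_{n\to\infty}\frac{\sigma_n}{s_n}\in(0,\infty)\qquad\text{and}\qquad\frac{R_n-\mu_n}{\sigma_n}\Rightarrow\xi.\tag{1.1}$$

Here $\xi$ is standard normal if $d\ge3$. If $d=2$, it is a negative multiple of $\gamma$, Varadhan's renormalized self-intersection local time of planar Brownian motion on $[0,1]$. Later work includes strong approximations (Hamana (1998), Bass and Kumagai (2002), Bass and Rosen (2005)), moderate deviations (see Chen (2010)) and limit laws for other functionals of the visited set (for example, Adhikari and Okada (2026)). These results do not determine $\mathbb P(R_n=k)$. To our knowledge, a local form of (1.1) has not been established in any dimension $d\ge2$, even for the simple random walk. In the plane, one must also show that $\gamma$ has a continuous density, and we know of no earlier proof of this.

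Our purpose is to settle these questions. We start from the coupling in Lemma 2.1 of Xia and Zhang (2009). There, a two-state Markov chain is cut at stopping times into independent blocks, and some blocks are altered so that the count changes while their total duration and the remaining trajectory do not. Two difficulties arise for the range. First, unit changes provide smoothness on a scale of at most $\sqrt n$, which is too small when $d=2,3$. We therefore fit the size of the blocks to the frequency at which the characteristic function is evaluated. Second, the range is not additive over blocks. We deal with this by showing that many blocks occupy regions which the rest of the walk never enters.

Several other ideas are borrowed. The use of conditionally independent components to turn an integral limit theorem into a local one appears in McDonald (1979), Penrose and Peres (2011) and Röllin and Ross (2015). Bollobás, Fill and Riordan (2017) smooth on many scales in their study of Quicksort. The counting in Lemma 2.5 is modelled on the pattern theorem of Kesten (1963), and the repeated halving in Section 3 is that of Le Gall (1986).

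Throughout, $c$ and $C$ are positive constants that depend only on the step distribution and may change from line to line. We put $P_n(k)=\mathbb P(R_n=k)$ and $\Delta g(k)=g(k+1)-g(k)$, and $d_{\rm TV}$ denotes the total variation distance.

**Theorem 1.1.** *Let $d\ge2$.*

1. *For all $n\ge1$ and $|t|\le\pi$,*
$$|\mathbb Ee^{itR_n}|\le C\exp\{-c(s_n|t|)^{1/3}\},\tag{1.2}$$
$$d_{\rm TV}(\mathcal L(R_n),\mathcal L(R_n+1))\le C/s_n.\tag{1.3}$$

2. *The variable $\xi$ has a $C^\infty$ density $f$. For every $j\ge0$, as $n\to\infty$,*
$$\sup_{k\in\mathbb Z}\Big|\sigma_n^{j+1}\Delta^jP_n(k)-f^{(j)}\Big(\frac{k-\mu_n}{\sigma_n}\Big)\Big|\to0.\tag{1.4}$$
*Moreover, with $f_n(k):=\sigma_n^{-1}f((k-\mu_n)/\sigma_n)$,*
$$\sum_{k\in\mathbb Z}|P_n(k)-f_n(k)|\to0.\tag{1.5}$$

For the second result, we fit two moments as in Xia and Zhang (2009). If $\sigma_n^2<\mu_n$, let $Q_n$ be the binomial distribution with $\lfloor\mu_n^2/(\mu_n-\sigma_n^2)\rfloor$ trials and mean $\mu_n$. Otherwise, let $Q_n$ be the negative binomial distribution with mean $\mu_n$ and variance $\sigma_n^2$, or the Poisson distribution if these are equal.

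**Theorem 1.2.** *If $d\ge4$, then for all sufficiently large $n$,*
$$\sup_k|P_n(k)-f_n(k)|\le\frac Cn,\qquad\sum_k|P_n(k)-f_n(k)|\le\frac C{\sqrt n},\tag{1.6}$$
$$d_{\rm TV}(\mathcal L(R_n),Q_n)\le\frac C{\sqrt n}.\tag{1.7}$$

**Remark 1.1.** For $d\ge4$, (1.6) shows that the Kolmogorov distance in (1.1) has exact order $n^{-1/2}$; the lower bound holds because $R_n$ has atoms of that order. General Berry–Esseen theorems for weakly dependent sums, such as that of Jirak (2016), require a faster decay of dependence than the range has in low dimensions.

**Remark 1.2.** For $d\ge3$, (1.4) with $j\le2$ implies that $P_n$ is strictly log-concave on $\{|k-\mu_n|\le A\sigma_n\}$, for each fixed $A$ and all large $n$.

**Remark 1.3.** Integral limit theorems for the range are known under weaker assumptions on the steps. Our proof uses both symmetry and boundedness. We do not claim a rate in (1.4) or (1.5) for $d=2,3$.

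## 2. Preliminary studies of the range

Let $|\cdot|$ be the maximum norm and $p_n(y)=\mathbb P(S_n=y)$. Let $I(a,b)$ be the number of sites common to two independent copies of the walk, started at $0$ and run for $a$ and $b$ steps. Besides (1.1), the invariance principle and Hoeffding's maximal inequality, we use the following known facts.

**(F1)** We have $\mathbb EI(n,n)\le Cs_n$, and $\mathbb EI(n,n)\le C\log(n+1)$ if $d\ge4$. For integers $p\ge1$, $\mathbb E[I(n,n)^p]\le(p!)^2(\mathbb EI(n,n))^p$. See Le Gall (1986), Le Gall and Rosen (1991) and Chen (2010).

**(F2)** For $A\ge1$, $\liminf_m\mathbb P(R_m\le\mu_m-As_m)\ge e^{-CA^2}$. This follows from (1.1) and, for $d=2$, from the theorem of Bass and Chen (2004) that $x^{-1}\log\mathbb P(\gamma\ge x)$ has a finite limit as $x\to\infty$.

**(F3)** We have $p_n(y)\le Cn^{-d/2}$. For fixed $L$ and large $n$, $p_n(y)\ge c_Ln^{-d/2}$ whenever $|y|\le L\sqrt n$ and $p_n(y)>0$ (Lawler and Limic (2010), Chapter 2).

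**(F4)** (Harnack inequality.) Let $K$ be a compact subset of a connected open set $O\subset\mathbb R^d$, and let $\ell$ be a sufficiently large integer. If $h\ge0$ is harmonic for the walk on $\ell O\cap\mathbb Z^d$, then $h(x)\le C_{K,O}h(y)$ for all $x,y\in\ell K\cap\mathbb Z^d$ (Lawler and Limic (2010), Section 6.3).

**Lemma 2.1.** *If $m\ge1$ and $k\ge4$ is a power of two, then*
$$3\mu_m-Cs_m\le\mu_{3m}\le3\mu_m,\qquad\mathbb EI(3m,km)\le Cs_m\log k.$$

**Proof.** Viewing the walk from time $a$ gives $\mathbb EI(a,b)=\mu_a+\mu_b-\mu_{a+b}$. Thus $\mu$ is subadditive and, by (F1), $\mu_{2j}/(2j)\ge\mu_j/j-Cs_j/j$. Iteration gives
$$\mu_{km}\ge k(\mu_m-Cs_m\log k).$$
The first claim now follows from $\mu_{4m}\le\mu_{3m}+\mu_m$.

The increment $\mu_j-\mu_{j-1}$ is the probability of no return to $0$ in $j$ steps, so $\mu$ is concave. Hence
$$\mu_{(k+3)m}-\mu_{km}\ge\frac3k(\mu_{2km}-\mu_{km})\ge3\mu_m-Cs_m\log k,$$
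which gives the second claim. $\square$

We now define the blocks. Fix a large integer $\ell_0$, depending only on the step distribution and exceeding the largest step. For $\ell\ge\ell_0$ and $v\in\mathbb Z^d$, the *core* and the *box* with label $v$ are
$$B_v=\{x:|x-10\ell v|\le\ell\},\qquad D_v=\{x:|x-10\ell v|\le3\ell\}.$$
An *excursion* with label $v$ is a path $\omega$ of positive probability that starts in $B_v$ and stops when it first leaves $D_v$. Let $V(\omega)$ be the number of sites of $B_v$ that it visits. Two excursions are *equivalent*, written $\omega\sim\omega'$, if they have the same first point, last point and duration, and visit the same set of sites outside $B_v$.

**Lemma 2.2.** *There is $c_1>0$ with the following property. For each $t\in(0,\pi]$, one can choose $\ell=\ell(t)\ge\ell_0$ with $s_{\ell^2}\le C/t$ such that, for every $x\in B_0$, two copies $\omega,\omega'$ of the walk started at $x$ and stopped on leaving $D_0$ can be coupled to satisfy*
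$$\mathbb P\big(\omega\sim\omega',\ c_1\le t|V(\omega)-V(\omega')|\le\pi\big)\ge c_1.\tag{2.1}$$

**Proof.** Let $A$ be a large constant, fixed below. Let $m\ge m_0(A)$ and $\ell=\lceil A^2\sqrt m\rceil$. Constants that depend on $A$ carry a subscript $A$. Call a path of $3m$ steps *thin* if it visits at most $3\mu_m-As_m$ sites and stays within $\ell/2$ of its first point. We first find a set $\mathcal Y\subset\mathbb Z^d$ such that
$$\mathbb P(S_{3m}\in\mathcal Y)\ge c,\qquad\mathbb P(\text{thin}\mid S_{3m}=y)\ge c_A\quad(y\in\mathcal Y).\tag{2.2}$$

Consider the paths of $m$ steps that visit at most $\mu_m-As_m$ sites and stay within $A^{3/2}\sqrt m$ of their first point. By (F2) and Hoeffding's inequality, they have total probability at least $\frac12e^{-CA^2}-Ce^{-cA^3}$, which is positive for large $A$. For some cube $\Gamma$ of side $\sqrt m$, those with displacement in $\Gamma$ have probability at least $c_A$. By symmetry, so do those with displacement in $-\Gamma$.

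Let $E$ be the event that the first $m$ steps form a path of the first kind and the next $m$ steps form one of the second kind. Then $\mathbb P(E)\ge c_A$, and $|S_{2m}|\le\sqrt m$ on $E$. Let $E'$ be the event that the third group of $m$ steps visits at most $\mu_m+As_m$ sites and stays within $C_0\sqrt m$ of its first point. We choose $C_0$, independently of $A$, so that $\mathbb P(E')\ge1/2$. For large $A$, the path is thin on $E\cap E'$.

Put $\nu(y)=\mathbb P(E',S_{3m}=y\mid E)$. This measure has mass at least $1/2$, is bounded by $Cm^{-d/2}$ and is supported on $|y|\le(C_0+1)\sqrt m$. Hence $\nu\le Cp_{3m}$ by (F3). The set $\mathcal Y=\{y:\nu(y)\ge p_{3m}(y)/4>0\}$ has $\nu(\mathcal Y)\ge1/4$, which gives the first part of (2.2). The second part holds because
$$\mathbb P(\text{thin}\mid S_{3m}=y)\ge\mathbb P(E)\nu(y)/p_{3m}(y).$$

Now start $S$ at $x\in B_0$ and let $\tau$ be its exit time from $D_0$. Put $a=\ell^2$ and $a'=a+3m$. Obtain $S'$ by resampling the path on $(a,a')$, conditionally on the rest, and let $\omega,\omega'$ be the excursions of $S,S'$. Let $k$ be the power of two with $A\ell^2\le km<2A\ell^2$. Let $W$ be the number of sites visited by $S$ during $[a,a']$, and let $H$ be the number of these that are also visited during $[0,a]\cup[a',a'+km]$. Define $W',H'$ in the same way from $S'$. By Lemma 2.1, (1.1) and Markov's inequality,
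$$\mathbb P(|W-3\mu_m|+H>\lambda s_m)\le C\lambda^{-1}\log A,\qquad\lambda>0.\tag{2.3}$$

By the invariance principle and (2.2), the event
$$\{\tau>a,\ |S_a|\le\ell/2,\ S_{a'}-S_a\in\mathcal Y\}$$
has probability at least $c$, independently of $A$. Let $G$ be its intersection with the three events
$$\{\tau\le km\},\qquad\Big\{\max_{a\le i\le a'}|S_i-S_a|\le\ell/2\Big\},\qquad\{|W-3\mu_m|+H\le As_m/2\}.$$
Their probabilities tend to $1$ as $A\to\infty$, uniformly in $m$ and $x$. We fix $A\ge2$ so large that $\mathbb P(G)\ge c/2$.

By (2.2), with probability at least $c_A$, the event $G$ occurs and $S'$ is thin on $[a,a']$. By (2.3), for a large fixed $\lambda$, this remains true with a smaller $c_A$ if we also require $|W'-3\mu_m|+H'\le\lambda s_m$. On the resulting event, both paths stay in $B_0$ during $[a,a']$, so $\omega\sim\omega'$. Furthermore, $V(\omega)-V(\omega')=U-U'$, where $U$ and $U'$ count the sites which the respective excursions visit only during $(a,a')$. Since $W-H\le U\le W$ and $W'-H'\le U'\le W'$, we obtain
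$$s_m\le V(\omega)-V(\omega')\le A_1s_m,\qquad A_1:=A+\lambda.$$

If $t\le t_0:=\pi/(A_1s_{m_0})$, take the largest $m$ with $A_1s_mt\le\pi$. As $s_{m+1}\le2s_m$, we have $s_mt\ge\pi/(2A_1)$, and (2.1) follows. Also, $s_{\ell^2}\le(\ell^2/m)s_m\le C/t$.

If $t>t_0$, take $\ell=\ell_0$. There is an excursion from $x$ that passes through $0$ and has at most $C\ell$ steps. For small $c$, the sites reachable from $0$ in at most $c\ell$ steps form a connected subset of $B_0$ whose size is of order $\ell^d$. Since $\ell_0$ is large, the excursion does not cover this set. It therefore visits some $y\in B_0$ and misses some $y'\in B_0$ that is one step from $y$. At a visit to $y$, insert either the detour $y\to y'\to y$ or a detour to the next point of the excursion and back. The two resulting excursions are equivalent, their values of $V$ differ by one, and each has probability at least $c$. A coupling under which they occur together with probability $c$ satisfies (2.1). $\square$

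For the rest of this section, fix $t\in(0,\pi]$ and $\ell=\ell(t)$. No constant will depend on $t$. For an excursion $\omega$, let $\psi(\omega)$ be the conditional expectation of $e^{itV}$ given the equivalence class of $\omega$, for the walk started at the first point of $\omega$.

**Lemma 2.3.** *There is $c_2\in(0,1)$ such that $\mathbb P(|\psi(\omega)|\le1-c_2)\ge c_2$ for every starting point in a core.*

**Proof.** By translation invariance, we may use the core $B_0$. Choose a function $g$ of the class with $|g|=1$ and $g\psi=|\psi|$. Under the coupling of Lemma 2.2,
$$\mathbb E|\psi(\omega)|=\tfrac12\mathbb E\big[g(\omega)e^{itV(\omega)}+g(\omega')e^{itV(\omega')}\big]\le1-c_1\{1-\cos(c_1/2)\}=:1-2c_2.$$
The claim follows because $0\le|\psi|\le1$. $\square$

Call an excursion *good* if $|\psi|\le1-c_2$. We cut the walk at stopping times as follows. Set $\tau_0=0$. For $j\ge1$, let $\rho_j$ be the first time at or after $\tau_{j-1}$ at which the walk is in a core, let $v_j$ be the label of that core, and let $\tau_j$ be the next exit time from $D_{v_j}$. All these times are almost surely finite. Let $\omega_j$ be the excursion on $[\rho_j,\tau_j]$ and let $\eta_j$ be the indicator that it is good.

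For a finite word $w$ with symbols in $\mathbb Z^d\times\{0,1\}$, write $\mathbb P[w]$ for the probability that the sequence $(v_j,\eta_j)_{j\ge1}$ begins with $w$. Let $\mathbf e$ be the first coordinate vector.

**Lemma 2.4.** *There is $c_3\in(0,1)$ such that, if $w'$ is obtained from $w$ by inserting $(v+\mathbf e,1)$ immediately after a symbol with label $v$, then $\mathbb P[w']\ge c_3\mathbb P[w]$.*

**Proof.** Suppose that the insertion follows the $j$th symbol. Let $h(x)$ be the probability that the sequence generated by a walk started at $x$ begins with the part of $w$ after that symbol. The function $h$ is nonnegative and harmonic outside the cores.

An excursion with label $u$ ends in the shell $\Lambda_u=\{x:3\ell\le|x-10\ell u|\le4\ell\}$. The complement of the cores is connected, since $d\ge2$. Thus (F4) gives $h(y)\ge ch(x)$ for $x\in\Lambda_v$ and $y\in\Lambda_{v+\mathbf e}$.

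From any $x\in\Lambda_v$, the next core entered is $B_{v+\mathbf e}$ with probability at least $c$, by the invariance principle. The ensuing excursion is good with probability at least $c_2$, and it ends in $\Lambda_{v+\mathbf e}$. The probability, starting from $x$, of the inserted symbol followed by the rest of $w$ is therefore at least $c_3h(x)$. The strong Markov property at $\tau_j$ completes the proof. $\square$

Call a symbol of $w$ *free* if its second entry is $1$ and its label occurs only once in $w$. Let $N(w)$ be the number of free symbols. Put $k_n=\max\{j:\tau_j\le n\}$ and $w_n=(v_j,\eta_j)_{j\le k_n}$.

**Lemma 2.5.** *If $M:=n/\ell^2\ge1$, then $\mathbb P(N(w_n)\le cM^{1/3})\le Ce^{-cM^{1/3}}$.*

**Proof.** We may assume that $M$ is large. Given the past, each excursion lasts at least $\ell^2$ steps with probability at least $c$. Hence
$$\mathbb P(k_n>CM)\le Ce^{-cM}.\tag{2.4}$$

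Let $J(w)$ be the number of lines parallel to $\mathbf e$ that contain a label of $w$. For $i\ge0$, let $T_i$ be the first time at which the second coordinate of the walk has absolute value at least $(20i+5)\ell$. Given the path up to $T_i$, there is probability at least $c$ that, before $T_{i+1}$, the walk enters a core whose label has second coordinate $\pm(2i+1)$. The corresponding excursion also ends before $T_{i+1}$, and different values of $i$ give different lines. Moreover, $\mathbb P(T_i>n)\le Ce^{-cM/i^2}$ for $i\ge1$, because the walk leaves the slab with probability at least $c$ in each period of $i^2\ell^2$ steps. Taking $i=\lfloor M^{1/3}\rfloor$ and using a binomial tail bound, we find an integer $J_0\ge cM^{1/3}$ such that
$$\mathbb P(J(w_n)<J_0)\le Ce^{-cM^{1/3}}.\tag{2.5}$$

Put $r=\lfloor c_3J_0/8\rfloor$. Let $\mathcal W_k$ be the set of words of length $k$ with $J(w)\ge J_0$ and $N(w)\le r$. Given $w\in\mathcal W_k$, choose $r$ of its lines. On each chosen line, take the label $v$ that lies furthest in the direction $\mathbf e$, and insert $(v+\mathbf e,1)$ after its first occurrence.

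The inserted labels are distinct and do not occur in $w$. The new word $w'$ therefore has $N(w')=N(w)+r\le2r$, and Lemma 2.4 gives $\mathbb P[w']\ge c_3^r\mathbb P[w]$. Each $w$ produces at least $\binom{J_0}r$ distinct words $w'$. Each $w'$ comes from at most $\binom{2r}r\le4^r$ words $w$, since $w$ is recovered by deleting $r$ free symbols. The words of length $k+r$ have total probability one, so
$$\sum_{w\in\mathcal W_k}\mathbb P[w]\le\frac{4^r}{c_3^r\binom{J_0}r}\le\Big(\frac{4r}{c_3J_0}\Big)^r\le2^{-r}.$$
Summing over $k\le CM$ and using (2.4) and (2.5) proves the lemma. $\square$

## 3. Proofs of the main results

**Proof of (1.2).** We may take $t>0$. Let $\ell=\ell(t)$. If $n<\ell^2$, then $s_nt\le C$ and there is nothing to prove. Otherwise,
$$M=n/\ell^2\ge s_n/s_{\ell^2}\ge cs_nt.$$

Condition on the equivalence classes of all the excursions and on the paths between excursions. This determines all the times $\rho_j,\tau_j$ and all the symbols $(v_j,\eta_j)$. The probability of a path is the product of the probabilities of its pieces, and any excursion can be replaced by an equivalent one. The excursions are therefore conditionally independent, each with the law of the walk conditioned on its class.

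Let $\mathcal J$ be the set of positions of the free symbols of $w_n$, omitting the one with label $v_{k_n+1}$ if there is one. Condition also on the excursions $\omega_j$ with $j\notin\mathcal J$. For $j\in\mathcal J$, the core $B_{v_j}$ is visited up to time $n$ only by $\omega_j$, and the set of sites visited outside these cores is now fixed. Thus $R_n$ is a constant plus $\sum_{j\in\mathcal J}V(\omega_j)$. By Lemma 2.5,
$$|\mathbb Ee^{itR_n}|\le\mathbb E\prod_{j\in\mathcal J}|\psi(\omega_j)|\le\mathbb E(1-c_2)^{N(w_n)-1}\le Ce^{-cM^{1/3}}.\qquad\square$$

From now on, $\bar X=X-\mathbb EX$ and $\phi_n(t)=\mathbb Ee^{it\bar R_n}$.

**Proof of (1.3)–(1.5).** Since $|\phi_n''|\le\sigma_n^2$, Taylor's formula gives
$$|\phi_n'(t)|\le h^{-1}(|\phi_n(t)|+|\phi_n(t-h)|)+h\sigma_n^2,\qquad h>0.$$
For $t\ge2/s_n$, take $h=s_n^{-1}\exp\{-c'(s_nt)^{1/3}\}$ with $c'$ small. For smaller $t$, use $|\phi_n'|\le\sigma_n$. Together with (1.2), this yields
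$$|\phi_n(t)|+s_n^{-1}|\phi_n'(t)|\le C\exp\{-c(s_n|t|)^{1/3}\},\qquad|t|\le\pi.\tag{3.1}$$
If $\hat a(t)=\sum_ka_ke^{it(k-\mu_n)}$, then the Cauchy–Schwarz inequality with weights $1+(k-\mu_n)^2/s_n^2$ and Parseval's identity give
$$\Big(\sum_k|a_k|\Big)^2\le C\int_{-\pi}^{\pi}\big(s_n|\hat a(t)|^2+s_n^{-1}|\hat a'(t)|^2\big)\,dt.\tag{3.2}$$
Taking $\hat a(t)=(1-e^{it})\phi_n(t)$ proves (1.3).

Let $\phi$ be the characteristic function of $\xi$. By (1.1) and uniform integrability, $\phi_n(u/\sigma_n)$ and its derivative in $u$ converge to $\phi(u)$ and $\phi'(u)$. Hence $|\phi(u)|+|\phi'(u)|\le Ce^{-c|u|^{1/3}}$, and $\xi$ has a $C^\infty$ density $f$. With $x=(k-\mu_n)/\sigma_n$, Fourier inversion gives
$$\sigma_n^{j+1}\Delta^jP_n(k)=\frac1{2\pi}\int_{-\pi\sigma_n}^{\pi\sigma_n}\{\sigma_n(e^{-iu/\sigma_n}-1)\}^j\phi_n(u/\sigma_n)e^{-iux}\,du.$$
By (3.1) and dominated convergence, the factor multiplying $e^{-iux}$, extended by zero, converges in $L^1(\mathbb R)$ to $(-iu)^j\phi(u)$. This proves (1.4).

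By Plancherel's theorem, $(1+|x|)f'\in L^2$, so $f'\in L^1$. It follows that $|\sum_kf_n(k)-1|\le\|f'\|_1/\sigma_n$. Also, $\sum_k(P_n(k)-f_n(k))_+\to0$, by (1.4) on $|k-\mu_n|\le A\sigma_n$ and Chebyshev's inequality elsewhere. These two facts give (1.5). $\square$

For Theorem 1.2, assume $d\ge4$. Put $n'=\lfloor n/2\rfloor$ and $n''=n-n'$. Seen from time $n'$, the path consists of two independent walks started at $0$, of lengths $n'$ and $n''$. Let $T$ be the sum of their centred ranges and let $I$ be the number of their common sites. Then
$$\bar R_n=T-\bar I.\tag{3.3}$$

Repeated halving expresses $\bar R_n$ as a sum over levels, plus $n$ independent bounded centred terms. Level $i$ consists of at most $2^i$ independent centred terms, each with $L^p$ norm at most $C_p\log(2+n2^{-i})$ by (F1). The Marcinkiewicz–Zygmund inequality therefore gives $\|\bar R_n\|_p\le C_p\sqrt n$.

We write $X\preceq n^a$ if $\|X\|_p\le C_{p,\varepsilon}n^{a+\varepsilon}$ for all $p\ge1$ and $\varepsilon>0$. Thus $I\preceq1$ and $T\preceq n^{1/2}$. By truncation, if $X\preceq n^a$, $|Y|\le n^C$ and $\mathbb E|Y|\preceq n^b$, then $\mathbb E|XY|\preceq n^{a+b}$. The next lemma shows that $I$ and $T$ are nearly independent.

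**Lemma 3.1.** *Uniformly over $C^2$ functions $F:\mathbb R\to\mathbb C$ with $|F'|\le\sqrt n$ and $|F''|\le1$,*
$$|\mathbb E[\bar IF(T)]|\preceq n^{19/20}.$$

**Proof.** We may assume that $F(0)=0$. Put $b_0=2\lceil n^{3/5}\rceil$ and $b=b_0\lceil n^{1/5}\rceil$. Cut each of the two walks into long blocks of $b$ steps, the last possibly incomplete. Cut each complete long block into short blocks of $b_0$ steps. Let $Z_i$ be the sum of the centred ranges of the short blocks in long block $i$, with $Z_i=0$ for an incomplete block. Put $Z=\sum_iZ_i$.

There are $O(n^{2/5})$ short blocks. The overlap of any block with the earlier part of its own walk is $\preceq1$, and the centred range of an incomplete block is $\preceq n^{2/5}$. Hence
$$T-Z\preceq n^{2/5},\qquad\text{and also}\qquad\max_i|Z_i|\preceq n^{2/5}.$$

Let $\mathcal S$ be the $\sigma$-field generated by the displacements of the long blocks. Given $\mathcal S$, these blocks are independent. Mark a long block if it starts within $2\sqrt b\log n$ of the start of a long block of the other walk. The marks are $\mathcal S$-measurable. By (F3), their expected number is at most
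$$C(\log n)^d\sum_{0\le i,j\le n}(1+i+j)^{-d/2}\preceq1.$$

Let $I^*$ count the sites visited by marked blocks of both walks, and let $Z^*$ be the sum of the $Z_i$ over unmarked blocks. Then $I^*$ and $Z^*$ are conditionally independent given $\mathcal S$, and $\mathbb E|Z-Z^*|\preceq n^{2/5}$. Moreover, $I=I^*$ unless some long block moves more than $\sqrt b\log n$ from its start, which has probability at most $Ce^{-c\log^2n}$.

In $\mathbb E[(I-\mathbb EI)F(T)]$, replace $I,T$ by $I^*,Z^*$. By conditional independence, $F(Z^*)$ may then be replaced by $\mathbb E[F(Z^*)\mid\mathcal S]$. Replacing $I^*,Z^*$ by $I,Z$, we obtain
$$|\mathbb E[\bar IF(T)]-\mathbb E[\bar I\Phi]|\preceq n^{9/10},\qquad\Phi:=\mathbb E[F(Z)\mid\mathcal S].\tag{3.4}$$

Put $h_i=\mathbb E[Z_i\mid\mathcal S]$ and $\Phi_i=\mathbb E[F(Z-Z_i)\mid\mathcal S]$. The latter does not depend on the displacement of block $i$. Taylor's formula and conditional independence give $|\Phi-\Phi_i|\le\sqrt n|h_i|+\mathbb E[Z_i^2\mid\mathcal S]$. By the Efron–Stein inequality,
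$$\operatorname{Var}\Phi\le Cn^{1/5}(n\mathbb Eh_1^2+\mathbb EZ_1^4),\tag{3.5}$$
where block $1$ is complete.

By exchangeability of the short blocks, $h_1$ has the law of $(b/b_0)\mathbb E[\bar R_{b_0}\mid S_b]$. The variable $\bar R_{b_0}$ has mean zero and is unchanged under $S\mapsto-S$. Thus, with $k=b-b_0$,
$$\mathbb E[\bar R_{b_0};S_b=y]=\tfrac12\mathbb E\big[\bar R_{b_0}\{p_k(y+S_{b_0})+p_k(y-S_{b_0})-2p_k(y)\}\big].$$
Let $\hat p$ be the characteristic function of a step. If $z$ is reachable in an even number of steps, then $e^{i\theta\cdot z}=1$ at each of the finitely many points of the torus where $|\hat p(\theta)|=1$. Since $|\hat p|$ decreases quadratically near those points,
$$|p_k(y+z)+p_k(y-z)-2p_k(y)|\le C\int_{[-\pi,\pi]^d}|\hat p(\theta)|^k(1-\cos\theta\cdot z)\,d\theta\le C|z|^2k^{-1-d/2}.$$
Hence $|\mathbb E[\bar R_{b_0};S_b=y]|\le Cb_0^{3/2}b^{-1-d/2}$. We sum this over $|y|\le\sqrt b\log n$; the other values of $y$ are negligible by Hoeffding's inequality. The result is $\mathbb E|h_1|\preceq n^{3/10}$.

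As $h_1\preceq n^{2/5}$, it follows that $\mathbb Eh_1^2\preceq n^{7/10}$. Now (3.5) gives $\operatorname{Var}\Phi\preceq n^{19/10}$, and the lemma follows from (3.4) and the Cauchy–Schwarz inequality. $\square$

**Proof of (1.6).** Let $g_n(t)=e^{-\sigma_n^2t^2/2}$ and $\delta_n=\phi_n-g_n$. Then
$$\delta_n=\epsilon_n+\phi_{n''}\delta_{n'}+g_{n'}\delta_{n''},\qquad\epsilon_n:=(\phi_n-\phi_{n'}\phi_{n''})-(g_n-g_{n'}g_{n''}).\tag{3.6}$$
The function $\epsilon_n$ and its first two derivatives vanish at $0$.

Write $u=|t|\sqrt n$, and suppose first that $u\le\log^4n$. Put $\Psi(x)=x^3e^{itx}$. By (3.3),
$$(\phi_n-\phi_{n'}\phi_{n''})'''(t)=-i\,\mathbb E[\Psi(T-\bar I)-\Psi(T)].$$
Taylor's formula gives $\Psi(T-\bar I)-\Psi(T)+\bar I\Psi'(T)\preceq n^{1/2}$. Multiply $\Psi'$ by a smooth cut-off on the scale $n^{1/2+\varepsilon}$. This changes $\mathbb E[\bar I\Psi'(T)]$ negligibly, and the product satisfies the hypotheses of Lemma 3.1 after division by $C_\varepsilon n^{4\varepsilon}$. As $\varepsilon$ is arbitrary, the displayed third derivative is $\preceq n^{19/20}$.

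Lemma 3.1 with $F(x)=\sqrt n\,x$ also gives
$$|\sigma_n^2-\sigma_{n'}^2-\sigma_{n''}^2|=|\operatorname{Var}I-2\mathbb E[\bar IT]|\preceq n^{9/20}.$$
Since $|\partial_v\partial_t^3e^{-vt^2/2}|\le C\sqrt v$, we conclude that $|\epsilon_n'''(t)|\preceq n^{19/20}$, uniformly for $u\le\log^4n$. Integrating from $0$ in this range, and using (3.1) when $u>\log^4n$, we obtain
$$|\epsilon_n^{(j)}(t)|\le Cn^{0.98}|t|^{3-j}(1+u)^{-6},\qquad j=0,1,\quad|t|\le\pi.\tag{3.7}$$

We now iterate (3.6) down to $n=1$, where $|\delta_1^{(j)}(t)|\le C|t|^{3-j}$. Bounding the factors $\phi$ and $g$ by $1$ gives
$$|\delta_n(t)|\le C|t|^3\sum_{0\le i\le1+\log_2n}2^i(n2^{-i})^{0.98}\le Cn|t|^3.$$
When (3.6) is differentiated, the additional terms are $\phi_{n''}'\delta_{n'}+g_{n'}'\delta_{n''}$. By (3.1) and the last bound, they are at most $Cnt^2u(1+u)^{-6}$ in modulus. With $u_i=2^{-i/2}u$, iteration therefore gives
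$$|\delta_n'(t)|\le Cnt^2\Big(1+\sum_{i\ge0}u_i(1+u_i)^{-6}\Big)\le Cnt^2.$$
Substitute these two bounds once more into (3.6) and its derivative, this time using (3.1) and the decay of $g_{n'}$. The result is
$$|\delta_n(t)|+n^{-1/2}|\delta_n'(t)|\le Cn^{-1/2}(1+u)^{-3},\qquad|t|\le\pi.\tag{3.8}$$

By Poisson summation, $\sum_kf_n(k)e^{it(k-\mu_n)}-g_n(t)$ and its derivative are $O(e^{-cn})$ on $[-\pi,\pi]$. Hence the transform of $P_n-f_n$ also satisfies (3.8). Fourier inversion gives the first bound in (1.6), and (3.2) gives the second. $\square$

**Proof of (1.7).** Both $\mu_n$ and $\sigma_n^2$ have order $n$. The law $Q_n$ has mean $\mu_n$ and variance $\sigma_n^2+O(1)$, the error being due to rounding the number of trials. Let $\chi_n$ be its centred characteristic function. The explicit binomial, Poisson and negative binomial formulas give
$$|\chi_n(t)|\le e^{-cnt^2},\qquad|\chi_n'(t)|\le Cn|t|e^{-cnt^2},\qquad|t|\le\pi,$$
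and $|(\log\chi_n)'''|\le Cn$ in a fixed neighbourhood of $0$. By Taylor's formula, $\chi_n-g_n$ satisfies (3.8), and hence so does $\phi_n-\chi_n$. An application of (3.2) completes the proof. $\square$
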